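\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\gh}{gh}
\DeclareMathOperator{\Res}{Res}

\title[Short formulas over every ring]{Short formulas for elementary symmetric polynomials over every ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Interpolation gives formulas of quadratic size for the elementary symmetric polynomials, provided that the ground field has enough elements. Over a fixed finite field, the best known bound has been the $n^{O(\log\log n)}$ of Hrube\v{s} and Yehudayoff. We show that no hypothesis on the field is needed. The elementary symmetric polynomials have division-free formulas of depth $O(\log n)$, and hence of polynomial size, over the integers and therefore over every commutative ring.

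The same holds for the coefficients of a product of $n$ arbitrary polynomials of degree $n$, for division with remainder, and for the resultant. It also follows that constant-depth circuits over an extension of polynomial degree can be replaced by polynomial-size formulas over the ground ring. The proof alternates between evaluation at algebraic points of logarithmic degree and a carry-save scheme for Witt coordinates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The elementary symmetric polynomials $e_d$, defined by
\[
\prod_{j=1}^n(1+x_jt)=\sum_{d=0}^n e_d(x_1,\dots,x_n)\,t^d,
\]
play a part in many areas of algebraic complexity, among them lower bounds (cf.\ \cite{NW,SW,CKSV}), homogenisation (cf.\ \cite{FLST}), and parallel computer algebra (cf.\ \cite{Reif,Eberly,AW}). For unrestricted $d$, three ways of writing them as formulas are known:
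\begin{enumerate}[label=(\roman*)]
\item divide and conquer, of size $n^{O(\log n)}$, over any ring;
\item Ben-Or's interpolation (see \cite{NW}), of size $O(n^2)$, over any field with more than $n$ elements; and
\item interpolation in a field extension, of size $n^{O(\log\log n)}$, over any field, due to Hrube\v{s} and Yehudayoff \cite{HY}.
\end{enumerate}
Only the second is of polynomial size, and its hypothesis is inherited by the results that build on interpolation. Andrews and Wigderson \cite{AW} compute resultants and greatest common divisors in constant depth when the characteristic is zero or large. Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi, and Saraf \cite{BKR} allow any characteristic, but still need a field of polynomial size. The best lower bound for the formula size of $e_d$ is $\Omega(d(n-d))$, proved by Chatterjee--Kumar--She--Volk \cite{CKSV} and extended to all fields by Orzel \cite{Orzel}.

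These results leave open whether $e_d$ has polynomial-size formulas over $\F_2$, or over $\Z$. We answer both questions affirmatively; see Table~\ref{table:size}.

\begin{theorem}\label{thm:main-symmetric}
For $n\ge2$ and $0\le d\le n$, the polynomial $e_d(x_1,\dots,x_n)$ has a formula over $\Z$ of depth $O(\log n)$ and size $n^{O(1)}$. The same is therefore true over every commutative ring, with the same implied constants.
\end{theorem}

\begin{table}[htbp]
\centering
\begin{tabular}{c||c|c|c}
\textbf{Construction} & \textbf{Field of size $>n$} & \textbf{Any field} & \textbf{Any ring}\\ \hline\hline
Divide and conquer & $n^{O(\log n)}$ & $n^{O(\log n)}$ & $n^{O(\log n)}$\\ \hline
Ben-Or & $\boldsymbol{O(n^2)}$ & --- & ---\\ \hline
\cite{HY} & $n^{O(\log\log n)}$ & $n^{O(\log\log n)}$ & ---\\ \hline
[Here] & $n^{O(1)}$ & $\boldsymbol{n^{O(1)}}$ & $\boldsymbol{n^{O(1)}}$
\end{tabular}
\medskip
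\caption{Upper bounds on the formula size of $e_d(x_1,\dots,x_n)$, uniformly in $d$.}\label{table:size}
\end{table}

The factors do not have to be linear.

\begin{theorem}\label{thm:main-product}
Let $n\ge2$ and $P_j=\sum_{a=0}^n y_{j,a}t^a$ for $j=1,\dots,n$, where the $y_{j,a}$ are variables. Every coefficient of $P_1\cdots P_n$ has a formula over $\Z$ of depth $O(\log n)$ and size $n^{O(1)}$.
\end{theorem}

Throughout, formulas compute formal polynomials. Over a fixed finite field, one may ask instead for the induced \emph{functions}, and these are known to be computable in logarithmic depth by Boolean methods (cf.\ \cite{Eberly}). Such a computation over $\F_2$ determines a polynomial only modulo the relations $x^2=x$, so it may fail when polynomials or elements of an extension are substituted for the variables.

The depth in both theorems is optimal up to a constant factor, since $e_1$ depends on $n$ variables. Nor can gates of unbounded fan-in bring it down to a constant at polynomial size, as they do over large fields. Indeed, on inputs from $\F_2$, the polynomial $e_{2^j}$ in $2^{j+1}-1$ variables is the majority function, to which Razborov's lower bound \cite{Razborov} applies.

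\subsection{Interpolation at algebraic points}

Interpolation at rational points has to divide by small primes; see Nissim--Schwartz--Spiizer \cite{NSS}. Evaluating at algebraic points, or equivalently reducing modulo polynomials of higher degree, is a classical alternative \cite{Winograd}. Spiizer and Steiner \cite{SS} use Gaussian points, one from each conjugate pair, to remove divisions from Toom--Cook interpolation, and they count the remaining ones by the elementary divisors of the evaluation matrix. We use these two devices in Lemma~\ref{lem:interpolation}, where points of logarithmic degree remove all divisions.

The difficulty is to multiply in the extension afterwards. A product of two elements in an extension of degree $m$ costs depth about $\log m$ over the ground ring. With $m\approx\log n$, this is the source of the $\log\log n$ in \cite{HY}. One can lift the residues and reduce them again, as Jung \cite{Jung} does for integer arithmetic, but every round of this adds a constant to the exponent.

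We avoid multiplying in the extension altogether. After lifting the residues, we rewrite the product in the form $\prod_w(1-z_wt^w)$. The \emph{Witt coordinates} $z_w$ can be computed in logarithmic depth over $\Z$, however many factors there are. It remains to expand this last product modulo $t^{k+1}$. Only $k^{2/3}$ of its factors have $w\le k^{2/3}$, and a monomial can use at most $k^{1/3}$ of the others. After evaluation at algebraic points, both parts become instances of the same problem with $k$ replaced by $O(k^{2/3}\log k)$. The depths of successive rounds then form a geometric series.

\subsection{Our contributions}

Besides Theorems~\ref{thm:main-symmetric} and~\ref{thm:main-product}, we obtain the following.

\begin{itemize}
\item \textbf{Descent from extensions.} Any constant-depth construction over an extension of polynomial degree yields polynomial-size formulas over the ground ring (Theorem~\ref{thm:descent}). For polynomial-size circuits and extensions of logarithmic degree, gate-by-gate simulation gives only size $n^{O(\log\log n)}$.
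\item \textbf{Polynomial arithmetic over every ring.} Power series inversion, division with remainder by a monic polynomial, and the resultant with a monic polynomial have depth $O(\log n)$ over $\Z$ (Corollary~\ref{cor:division} and Theorem~\ref{thm:resultant}). At the price of logarithmic depth, this removes the hypotheses on the field from the results of \cite{AW,BKR} on the resultant.
\item \textbf{Witt coordinates.} The first $k$ coefficients of a power series and its first $k$ Witt coordinates can be computed from one another in depth $O(\log k)$ over $\Z$ (Propositions~\ref{prop:expansion} and~\ref{prop:coordinates}). This is an integral substitute for the Girard--Newton conversion between coefficients and power sums, which is unavailable in small characteristic.
\end{itemize}

\subsection{Overview}

The model and the facts we need on Witt coordinates are in \S\ref{sec:prelim}. The carry-save scheme is analysed in \S\ref{sec:carry}. We prove Theorem~\ref{thm:main-symmetric} in \S\ref{sec:simple} and Theorem~\ref{thm:main-product} in \S\ref{sec:general}. Applications follow in \S\ref{sec:applications}, and open problems in \S\ref{sec:discussion}.

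\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Rings are commutative with $1$. We write $\log$ for the binary logarithm, $\ln$ for the formal logarithm of a power series, and $[t^j]F$ for the coefficient of $t^j$ in $F$. In a bound $O(\log n)$, we assume $n\ge2$. All implied constants are absolute; in particular, they do not depend on a ring or a prime.

\subsection{Computational model}\label{sec:model}

A \emph{formula over} a ring $S$ is a binary tree whose leaves are labelled by variables or elements of $S$ and whose inner nodes are labelled by $+$ or $\times$. Its size is the number of leaves, so a formula of depth $\Delta$ has size at most $2^\Delta$. The \emph{depth over $S$} of a polynomial $f$, written $\depth(f)$, is the least depth of a formula over $S$ computing $f$. If no ring is named, then $S=\Z$. A formula over $\Z$ may be read over any ring.

The letters $s,t,t_1,t_2,t_3,\rho,T$ denote \emph{auxiliary} variables, which never label a leaf. A polynomial in auxiliary variables has depth at most $\Delta$ if each of its coefficients does. We use the following rules without further comment.
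\begin{enumerate}[label=(\roman*)]
\item A sum or product of $N$ polynomials of depth at most $\Delta$, free of auxiliary variables, has depth at most $\Delta+\lceil\log N\rceil$. An $S$-linear combination costs one more.
\item Substituting polynomials of depth at most $\Delta$ for the variables of $f$ gives depth at most $\depth(f)+\Delta$.
\item A polynomial of degree at most $n$ in a single variable has depth $O(\log n)$.
\item The product of two polynomials in $t$, of degree at most $n$ and depth at most $\Delta$, has depth at most $\Delta+O(\log n)$.
\end{enumerate}

\subsection{Witt coordinates}\label{sec:witt}

The following facts are classical; see \cite{Hazewinkel}. Let $R$ be a ring. By removing one factor at a time, every $P\in1+tR[[t]]$ can be written uniquely as
\[
P=\prod_{w\ge1}\bigl(1-z_w(P)\,t^w\bigr),\qquad z_w(P)\in R.
\]
The \emph{Witt coordinate} $z_w(P)$ is an integer polynomial in $[t^1]P,\dots,[t^w]P$. It is homogeneous of degree $w$ when $[t^a]P$ is given degree $a$. In particular, there are integers $\gamma_{g,r}$ and homogeneous polynomials $c_i\in\Z[a,b]$ of degree $i$ such that
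\begin{align}
(1-T)^g&=\prod_{r\ge1}(1-\gamma_{g,r}T^r),\qquad g\in\Z,\label{eq:power}\\
(1-aT)(1-bT)&=\bigl(1-(a+b)T\bigr)\prod_{i\ge2}\bigl(1-c_i(a,b)T^i\bigr).\label{eq:carry}
\end{align}

The \emph{ghost components} of $P$ are $\gh_n(P)=[t^n](-tP'/P)$ for $n\ge1$. They satisfy $\gh_n(PQ)=\gh_n(P)+\gh_n(Q)$, and they determine $P$ if $R$ is torsion-free. Since $\gh_n(1-at^w)$ is $wa^{n/w}$ if $w\mid n$ and $0$ otherwise, we have
\begin{equation}\label{eq:ghost}
\gh_n(P)=\sum_{w\mid n}w\,z_w(P)^{n/w}.
\end{equation}

\section{Carry-save arithmetic}\label{sec:carry}

Equation~\eqref{eq:carry} can be read as an adder with sum $a+b$ and carries $c_i(a,b)$. As in carry-save addition of integers \cite{Wallace,PPZ}, we merge terms that become available at the same time. Theorem~\ref{thm:main-symmetric} needs only \S\ref{sec:carry-sum}. The result of \S\ref{sec:carry-product} is used in \S\ref{sec:general}.

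\subsection{Products of binomials}\label{sec:carry-sum}

Fix a ring $S$, put $\lambda=3/2$, and define $\cost(a)=\lambda^{\depth(a)}$ for a polynomial $a$ over $S$. We call $1-at^w$ a \emph{binomial} of \emph{weight} $w\ge1$, and assign to it the depth and cost of $a$. Consider a family of binomials with finitely many members of each weight. Its \emph{load} at $w$ is the total cost of its members of weight $w$.

\begin{lemma}\label{lem:carry}
Let $K\ge1$ and $\sigma\ge7$. Let $P$ be the product of a family of binomials whose load at $n$ is at most $Kn^\sigma$ for every $n$. Then $\cost(z_n(P))\le3Kn^\sigma$ for every $n$.
\end{lemma}

\begin{proof}
To \emph{merge} $1-at^w$ and $1-bt^w$ is to replace them by the factors on the right-hand side of \eqref{eq:carry} with $T=t^w$. This preserves the product of the family. Let $d$ be the larger of the depths of $a$ and $b$, and call $\lambda^d$ the \emph{price} of the merge. The sum $a+b$ has depth at most $d+1$. The carry $c_i(a,b)$ has weight $iw$. It is a linear combination of $i+1$ products of $i$ factors, so its depth is at most $d+2\log i+3$ and its cost is at most $4i^2\lambda^d$.

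We treat the weights $w=1,2,\dots$ in turn, merging until at most one binomial of weight $w$ is left. By uniqueness of the Witt coordinates, this binomial is $1-z_w(P)t^w$, and $z_w(P)=0$ if there is none. Let $\Phi_w$ be the load at $w$ when its turn begins.

First, as long as two binomials of weight $w$ have the same depth $d$, we merge them. This lowers the load at $w$ by at least $2\lambda^d-\lambda^{d+1}=\lambda^d/2$. If $\Phi'$ is the load that remains, these merges have total price at most $2(\Phi_w-\Phi')$.

The remaining binomials have depths $d_1<\dots<d_r$, and we merge them in this order. By induction, the sum of the first $j$ has depth at most $d_j+1$. The merge that absorbs the $j$-th one thus has price $\lambda^{d_j}$, and these merges have total price at most $\Phi'$.

Altogether, the merges at weight $w$ have price at most $2\Phi_w$, and the binomial that is left has cost at most $\lambda\Phi_w$. Counting the carries that arrive at weight $n$, we find
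\[
\Phi_n\le Kn^\sigma+\sum_{i\mid n,\ i\ge2}8i^2\,\Phi_{n/i}.
\]
Since $16\sum_{i\ge2}i^{2-\sigma}\le16\sum_{i\ge2}i^{-5}<1$, induction gives $\Phi_n\le2Kn^\sigma$. The claim follows, and it is trivial when $z_n(P)=0$.
\end{proof}

\begin{corollary}\label{cor:carry}
Let $N,k\le n$. If $P$ is congruent modulo $t^{k+1}$ to a product of $N$ binomials of depth at most $\Delta$ over $S$, then $z_1(P),\dots,z_k(P)$ have depth at most $\Delta+O(\log n)$ over $S$.
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:carry} with $K=n\lambda^\Delta$ and $\sigma=7$, and take logarithms.
\end{proof}

\subsection{Lifting a formula}\label{sec:carry-product}

For a polynomial $f=\sum_ef_e\,y^e\in\Z[y]$ in several variables, with $y^e$ running over the monomials, put
\[
\Lambda(f)(t)=\prod_e(1-y^et)^{f_e}.
\]
Then $\Lambda(f_1+f_2)=\Lambda(f_1)\Lambda(f_2)$, and $\gh_n(\Lambda(f))$ is obtained from $f$ by raising every variable to the $n$-th power. We show that computing $z_n(\Lambda(f))$ costs $O(\log n)$ extra depth only once, and not at every gate of a formula for $f$.

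\begin{prop}\label{prop:lift}
For $f\in\Z[y]$ and $n\ge1$, we have $\depth(z_n(\Lambda(f)))=O(\depth(f)+\log n)$.
\end{prop}

\begin{proof}
We show by induction on $\Delta$ that $\cost(z_n(\Lambda(f)))\le324^\Delta n^9$ whenever $\depth(f)\le\Delta$. If $f$ is a variable or an integer, then so are all Witt coordinates of $\Lambda(f)$.

Now let $a_u=z_u(\Lambda(f_1))$ and $b_v=z_v(\Lambda(f_2))$, and suppose that $\cost(a_u)\le Ku^9$ and $\cost(b_v)\le Kv^9$ for all $u,v$, where $K\ge1$. Lemma~\ref{lem:carry} gives $\cost(z_n(\Lambda(f_1+f_2)))\le6Kn^9$. For the product, we have
\begin{equation}\label{eq:witt-product}
\Lambda(f_1f_2)=\prod_{u,v\ge1}\bigl(1-a_u^{v/g}b_v^{u/g}t^{uv/g}\bigr)^{g},\qquad g=\gcd(u,v).
\end{equation}
Indeed, by \eqref{eq:ghost}, the $n$-th ghost component of either side is $\sum_{u\mid n,\ v\mid n}uv\,a_u^{n/u}b_v^{n/v}$.

Fix $u$ and consider the factors of \eqref{eq:witt-product} with $v\le u$. Write $h=v/g$ and $j=u/g$. Then $h\le j$, and the pair $(h,j)$ determines $v=uh/j$. By \eqref{eq:power}, the product of these factors is $H_u(a_ut^u)$, where
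\[
H_u(T)=\prod_{v\le u}\bigl(1-b_v^jT^h\bigr)^g=\prod_{v\le u}\prod_{r\ge1}\bigl(1-\gamma_{g,r}\,b_v^{rj}\,T^{rh}\bigr).
\]
The coefficient $\gamma_{g,r}b_v^{rj}$ has depth at most $\depth(b_v)+\log(rj)+2$, and hence cost at most $3rj\cdot Ku^9(h/j)^9$. A binomial of weight $i$ in this family has $h\mid i$ and $r=i/h$. As $\sum_{j\ge h}j^{-8}\le2h^{-7}$, the load at $i$ is at most
\[
3Ku^9\,i\sum_{h\mid i}h^8\sum_{j\ge h}j^{-8}\le6Ku^9\,i\sum_{h\mid i}h\le6Ku^9i^3.
\]
By Lemma~\ref{lem:carry} with $\sigma=7$, the coordinate $\beta_{u,i}=z_i(H_u)$ has cost at most $18Ku^9i^7$. Moreover, $\cost(a_u^i)\le\lambda i\,Ku^9$. Therefore
\[
H_u(a_ut^u)=\prod_{i\ge1}\bigl(1-\beta_{u,i}a_u^i\,t^{ui}\bigr),\qquad
\cost(\beta_{u,i}a_u^i)\le27Ku^9i^7=27K(ui)^9i^{-2}.
\]
Taken over all $u$, these binomials have load at most $27Kn^9\sum_ii^{-2}\le54Kn^9$ at $n$. The factors of \eqref{eq:witt-product} with $u<v$ are treated in the same way, with the roles of $a$ and $b$ exchanged. Thus $\Lambda(f_1f_2)$ is the product of a family with load at most $108Kn^9$ at $n$. Lemma~\ref{lem:carry} gives $\cost(z_n(\Lambda(f_1f_2)))\le324Kn^9$, which completes the induction.
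\end{proof}

\section{Products of simple factors}\label{sec:simple}

A \emph{simple factor} over $S$ is a polynomial over $S$ in auxiliary variables and at most one further variable, which equals $1$ when the auxiliary variables are set to $0$. Theorem~\ref{thm:main-symmetric} is the case $F_j=1+x_jt_1$ of the next result.

\begin{theorem}\label{thm:simple}
Let $F_1,\dots,F_N$ be simple factors over a ring $S$ in the auxiliary variables $t_1,t_2,t_3$. Suppose that $N\le n$ and that every $F_j$ has total degree at most $n$. Then $F_1\cdots F_N$ has depth $O(\log n)$ over $S$.
\end{theorem}

Let $z_1,z_2,\dots$ be variables, and let $E(k)$ be the depth over $\Z$ of
\[
W_k=\prod_{w\le k}(1-z_wt^w)\bmod t^{k+1}.
\]
For $j\le k$, the coefficient $[t^j]W_k$ does not depend on $k$, so $E$ is non-decreasing. Theorem~\ref{thm:simple} rests on two propositions, the first of which also enters the proof of the second.

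\begin{prop}\label{prop:reduction}
Let $F_j\in S[x_j,t]$, for $j=1,\dots,N$, be simple factors of degree at most $n$ in $x_j$, and let $N,k\le n$. Then $F_1\cdots F_N\bmod t^{k+1}$ has depth at most $E(k)+O(\log n)$ over $S$.
\end{prop}

\begin{prop}\label{prop:expansion}
We have $E(k)=O(\log k)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Put $B=n^2+1$. The product has degree less than $B$ in each auxiliary variable. Kronecker's substitution $(t_1,t_2,t_3)=(t,t^B,t^{B^2})$ therefore sends its monomials to distinct powers of $t$ below $t^{B^3}$. It also sends simple factors to simple factors. Now apply both propositions with $B^3$ in place of $k$ and $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
For $w\le k$, the coordinate $z_w(F_j)$ is a polynomial of degree at most $n^2$ in the single variable $x_j$, so it has depth $O(\log n)$. Modulo $t^{k+1}$, the product $P=F_1\cdots F_N$ is the product of the $Nk$ binomials $1-z_w(F_j)t^w$. By Corollary~\ref{cor:carry}, the coordinates $z_1(P),\dots,z_k(P)$ have depth $O(\log n)$. Substitute them into $W_k$.
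\end{proof}

The rest of this section proves Proposition~\ref{prop:expansion}.

\subsection{Interpolation without division}

\begin{lemma}\label{lem:interpolation}
For every $K\ge2$, there is a set $\mathcal F\subset\Z[t]$ of $O(K^3)$ monic polynomials, of degrees between $1$ and $\log K+1$, with the following property. For every ring $R$ and every $F\in R[t]$ of degree at most $K$, each coefficient of $F$ is an integer linear combination of the coefficients of the remainders $F\bmod f$, $f\in\mathcal F$. The combination depends on neither $R$ nor $F$.
\end{lemma}

\begin{proof}
For each prime $p\le K$, let $m_p$ be the least integer with $p^{m_p}>K$. Then $m_p\le\log K+1$ and $p^{m_p}\le K^2$. The polynomial $t^{p^{m_p}}-t\in\F_p[t]$ is square-free, and its irreducible factors have degree at most $m_p$. Let $\mathcal F$ consist of a monic integer lift of each of these factors, for every $p\le K$, together with $t,t-1,\dots,t-K$.

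Consider the map of free $\Z$-modules
\[
\{F\in\Z[t]:\deg F\le K\}\longrightarrow\bigoplus_{f\in\mathcal F}\Z[t]/(f).
\]
It is injective modulo every prime $p$. If $p\le K$, an element of the kernel modulo $p$ is divisible by $t^{p^{m_p}}-t$, whose degree exceeds $K$. If $p>K$, it has $K+1$ distinct roots in $\F_p$. Hence all $K+1$ elementary divisors of the map are units, and the map has a left inverse over $\Z$. This remains a left inverse after tensoring with $R$.
\end{proof}

\subsection{Expansion of Witt coordinates}

\subsubsection{Expansion scheme}\label{sec:scheme}

Let $k$ be large. Let $\mathcal F$ be the set from Lemma~\ref{lem:interpolation} for $K=k^2$, and put
\[
L=\lceil k^{2/3}\rceil,\qquad D=\lfloor k/L\rfloor,\qquad m=\lfloor2\log k\rfloor+1,\qquad Q=Dm.
\]
We separate the light factors of $W_k$ from the heavy ones by setting
\[
A=\prod_{w\le L}(1-z_wt^w),\qquad B_d=e_d\bigl(z_{L+1}t^{L+1},\dots,z_kt^k\bigr).
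\]
For $f\in\mathcal F$ and $w\ge1$, let $r_{f,w}=t\cdot(t^{w-1}\bmod f)\in\Z[t]$. This polynomial is congruent to $t^w$ modulo $f$, is divisible by $t$, and has degree at most $m$. We compute $W_k$ as follows.
\begin{enumerate}[label=(\Roman*)]
\item For every $f\in\mathcal F$, expand
\[
A_f=\prod_{w\le L}(1-z_wr_{f,w}),\qquad
G_f=\prod_{L<w\le k}\bigl(1-z_wt^Qr_{f,w}\bigr)\bmod t^{(D+1)Q+1}.
\]
\label{step:expand}
\item For $1\le d\le D$, read off $B_{f,d}=(-1)^d\sum_{j=1}^Q\bigl([t^{dQ+j}]G_f\bigr)\,t^j$.\label{step:read}
\item Reduce $A_f$ and the $B_{f,d}$ modulo $f$, and recover $A,B_1,\dots,B_D$ from these remainders by Lemma~\ref{lem:interpolation}.\label{step:interpolate}
\item Return $A\cdot\bigl(1+\sum_{d=1}^D(-1)^dB_d\bigr)\bmod t^{k+1}$.\label{step:return}
\end{enumerate}

\subsubsection{Correctness}

\begin{lemma}\label{lem:correct}
The scheme of \S\ref{sec:scheme} returns $W_k$.
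\end{lemma}

\begin{proof}
Let $\widetilde B_d=e_d(z_{L+1}r_{f,L+1},\dots,z_kr_{f,k})$. Before truncation, the product defining $G_f$ equals $\sum_d(-1)^dt^{dQ}\widetilde B_d$. For $d\ge1$, the polynomial $\widetilde B_d$ is divisible by $t$ and has degree at most $dm$. Hence the $d$-th summand involves only exponents in the interval $(dQ,(d+1)Q]$ if $1\le d\le D$, and only exponents above $(D+1)Q$ if $d>D$. This shows that $B_{f,d}=\widetilde B_d$ in \ref{step:read}.

Since $r_{f,w}\equiv t^w$ modulo $f$, we have $A_f\equiv A$ and $B_{f,d}\equiv B_d$ modulo $f$. The degrees of $A$ and of $B_1,\dots,B_D$ are at most $L^2\le k^2$ and $Dk\le k^2$, respectively. So Lemma~\ref{lem:interpolation} applies in \ref{step:interpolate}.

Finally, the product of the heavy factors is $\sum_d(-1)^dB_d$, and $B_d$ is divisible by $t^{dL}$. As $(D+1)L>k$, the terms with $d>D$ vanish modulo $t^{k+1}$. This justifies \ref{step:return}.
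\end{proof}

\subsubsection{Complexity}

\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
Both products in \ref{step:expand} consist of at most $k$ simple factors over $\Z$. The first has degree at most $Lm$ in $t$, and the second is needed only up to degree $(D+1)Dm$. Since $D\le k^{1/3}$, both numbers are at most $2k^{2/3}m$. This is at most $k^{3/4}$ once $k$ exceeds an absolute constant $k_0$.

By Proposition~\ref{prop:reduction}, all $A_f$ and $G_f$ have depth at most $E(\lfloor k^{3/4}\rfloor)+O(\log k)$. None of them is an input to another, so this depth is incurred only once. Steps \ref{step:read} and \ref{step:interpolate} form integer linear combinations of $k^{O(1)}$ terms. Step \ref{step:return} forms a sum and one product of two polynomials. By Lemma~\ref{lem:correct}, there is an absolute constant $C$ with
\[
E(k)\le E\bigl(\lfloor k^{3/4}\rfloor\bigr)+C\log k\qquad(k>k_0).
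\]
Summing the geometric series gives $E(k)\le E(k_0)+4C\log k$.
\end{proof}

This completes the proof of Theorem~\ref{thm:simple}, and with it that of Theorem~\ref{thm:main-symmetric}.

\section{Products of general factors}\label{sec:general}

The Witt coordinates of a simple factor were cheap because they involve one variable. The next proposition supplies them for an arbitrary factor.

\begin{prop}\label{prop:coordinates}
Let $P=1+y_1t+\dots+y_nt^n$, where the $y_a$ are variables. Then $z_1(P),\dots,z_n(P)$ have depth $O(\log n)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main-product}]
Put $B=n^2+1$, $k=n(B+n)$, and $Q_j=1+t^B(P_j-1)$. By Proposition~\ref{prop:coordinates}, applied with $k$ in place of $n$, the first $k$ Witt coordinates of each $Q_j$ have depth $O(\log n)$. By Corollary~\ref{cor:carry}, so do those of $Q_1\cdots Q_n$. This product has degree at most $k$, so it has depth $O(\log n)$ by Proposition~\ref{prop:expansion}. Now
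\[
Q_1\cdots Q_n=\sum_{d=0}^nt^{dB}\,e_d(P_1-1,\dots,P_n-1).
\]
Each $e_d(P_1-1,\dots,P_n-1)$ has degree less than $B$ and can be read off. The sum of these polynomials is $P_1\cdots P_n$.
\end{proof}

We prove Proposition~\ref{prop:coordinates} through three lemmas.

\subsection{Working one prime at a time}

For a prime $p\le n$, let $S_p\subset\Q$ be the ring obtained from $\Z$ by inverting all primes $q\le n$ other than $p$. We remove denominators by combining coprime multiples of the result, as in \cite{CK}.

\begin{lemma}\label{lem:glue}
Suppose that $f\in\Z[y]$ has depth at most $\Delta$ over $S_p$ for every prime $p\le n$. Then $f$ has depth at most $2\Delta+O(\log n)$ over $\Z$.
\end{lemma}

\begin{proof}
If $g$ has depth at most $\Delta$ over $S_p$, then there is a positive integer $M$, invertible in $S_p$, such that $Mg$ has depth at most $2\Delta$ over $\Z$. This is clear for a leaf. It follows in general by induction from
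\[
MM'gg'=(Mg)(M'g'),\qquad MM'(g+g')=M'(Mg)+M(M'g').
\]
Let $M_p$ be such an integer for $f$. All prime factors of $M_p$ are at most $n$, and $p\nmid M_p$. Thus the $M_p$ have greatest common divisor $1$, and $f$ is an integer linear combination of the at most $n$ polynomials $M_pf$.
\end{proof}

\subsection{Powers}

\begin{lemma}\label{lem:power}
Let $U=\sum_{a=0}^ny_at^a$ and $0\le r\le n$. Then $U^r$ has depth $O(\log n)$.
\end{lemma}

\begin{proof}
Fix a prime $p\le n$. For $0\le e\le n$, write $e!=p^{\nu(e)}\eta(e)$ with $p\nmid\eta(e)$, so that $\eta(e)$ is a unit of $S_p$. The polynomials
\[
F_a=\sum_{e=0}^n\eta(e)^{-1}(y_at^as)^e\rho^{\nu(e)},\qquad0\le a\le n,
\]
are simple factors over $S_p$ of total degree $O(n^2)$. By Theorem~\ref{thm:simple}, their product has depth $O(\log n)$ over $S_p$.

The exponent of $\rho$ records the power of $p$ that was left out of the denominators. If $e_0+\dots+e_n=r$, then $\sum_a\nu(e_a)\le\nu(r)$, because multinomial coefficients are integers. The multinomial theorem therefore gives
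\[
U^r=\sum_{v=0}^{\nu(r)}\frac{r!}{p^v}\,[s^r\rho^v]\prod_{a=0}^nF_a.
\]
The numbers $r!/p^v$ are integers, so $U^r$ has depth $O(\log n)$ over $S_p$. We conclude by Lemma~\ref{lem:glue}.
\end{proof}

\subsection{Necklace coordinates}

Let $P$ be as in Proposition~\ref{prop:coordinates}. For any $f\in\Z[y]$, we have $\Lambda(f)(t^w)\equiv1-ft^w\pmod{t^{w+1}}$. Removing one factor at a time, we obtain unique polynomials $N_w\in\Z[y]$ such that
\begin{equation}\label{eq:necklace}
P=\prod_{w\ge1}\Lambda(N_w)(t^w).
\end{equation}
Up to signs of the variables, these are the necklace polynomials of Metropolis and Rota \cite{MR}. Their usual formula divides by $w$. To avoid dividing by $p$, we compare $P^p$ with the image of $P$ under a lift of Frobenius, a device of Dwork \cite{Dwork}.

\begin{lemma}\label{lem:necklace}
The polynomials $N_1,\dots,N_n$ have depth $O(\log n)$.
\end{lemma}

\begin{proof}
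Let $\psi_j$ be the endomorphism of $\Q[y][[t]]$ that raises $t$ and every $y_a$ to the $j$-th power, and let $N=\sum_wN_wt^w$. Taking logarithms in \eqref{eq:necklace} gives $-\ln P=\sum_{j\ge1}\psi_j(N)/j$. By M\"obius inversion,
\[
N=-\sum_{d\ge1}\frac{\mu(d)}{d}\,\psi_d(\ln P).
\]
Fix a prime $p\le n$. Pairing each $d$ prime to $p$ with $pd$, we get
\begin{equation}\label{eq:moebius}
N=\sum_{p\,\nmid\,d}\frac{\mu(d)}{d}\,\psi_d(C),\qquad C=-\frac1p\ln\frac{P^p}{\psi_p(P)}.
\end{equation}
Write $P^p=\psi_p(P)+pG$. Then $G\in t\Z[y,t]$, and
\begin{equation}\label{eq:dwork}
C=\sum_{r\ge1}(-1)^r\,\frac{p^{r-1}}{r}\,G^r\,\psi_p(P)^{-r}.
\end{equation}
From now on, we work modulo $t^{n+1}$. Only $d\le n$ and $r\le n$ contribute to \eqref{eq:moebius} and \eqref{eq:dwork}. For these, the constants $\mu(d)/d$ and $p^{r-1}/r$ lie in $S_p$, since $p\nmid d$ and $p^r\nmid r$.

In the multinomial expansion of $P^p$, the terms in which one exponent equals $p$ add up to $\psi_p(P)$. With $y_0=1$, the other terms give
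\[
G=(p-1)!\,[s^p]\prod_{a=0}^n\ \sum_{e=0}^{p-1}\frac{(y_at^as)^e}{e!}.
\]
This is a product of simple factors over $S_p$, so $G$ has depth $O(\log n)$ over $S_p$ by Theorem~\ref{thm:simple}. By Lemma~\ref{lem:power}, the same holds for $G^r$ and for
\[
\psi_p(P)^{-r}\equiv\sum_{j=0}^n\binom{-r}{j}\bigl(\psi_p(P)-1\bigr)^j\pmod{t^{n+1}}.
\]
By \eqref{eq:dwork}, it holds for $C$. Applying $\psi_d$ adds at most $\lceil\log d\rceil$ to the depth, so by \eqref{eq:moebius} it holds for $N$. As $p\le n$ was arbitrary, Lemma~\ref{lem:glue} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coordinates}]
By \eqref{eq:necklace}, we have
\[
P\equiv\prod_{w\le n}\ \prod_{i\le n/w}\bigl(1-z_i(\Lambda(N_w))\,t^{iw}\bigr)\pmod{t^{n+1}}.
\]
There are at most $n^2$ binomials on the right. Each has depth $O(\log n)$ by Lemma~\ref{lem:necklace} and Proposition~\ref{prop:lift}. Apply Corollary~\ref{cor:carry}.
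\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Descent from extensions}

\begin{theorem}\label{thm:descent}
Let $S$ be a ring, and let $A=S[\theta]/(f)$ with $f$ monic of degree $m\le n$. Suppose that $g\in A[x]$ is computed by a circuit over $A$ of depth $\Delta$, whose sum and product gates have fan-in at most $n$. Write $g=\sum_{a<m}g_a\theta^a$ with $g_a\in S[x]$. Then every $g_a$ has a formula over $S$ of depth $O(\Delta\log n)$ and size $n^{O(\Delta)}$.
\end{theorem}

\begin{proof}
Represent the value of each gate by its $m$ coordinates. The coordinates of a leaf are variables or elements of $S$. A sum gate adds at most $\lceil\log n\rceil$ to their depth. At a product gate, we multiply at most $n$ polynomials in $\theta$ by Theorem~\ref{thm:main-product}. We then reduce modulo $f$, which is an $S$-linear map on at most $n^2+1$ coefficients. This adds $O(\log n)$ to the depth.
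\end{proof}

For instance, a family of polynomials over $\F_q$ that has constant-depth circuits of polynomial size over extensions of polynomial degree has polynomial-size formulas over $\F_q$. Taking $f=\theta^m$ and replacing each variable $x_j$ by $\theta x_j$ gives another case. Over any ring, the homogeneous components of polynomially bounded degree of a polynomial-size constant-depth circuit have polynomial-size formulas.

\subsection{Division with remainder}

\begin{corollary}\label{cor:division}
The first $n+1$ coefficients of $(1+y_1t+\dots+y_nt^n)^{-1}$ have depth $O(\log n)$. So do the coefficients of the quotient and remainder of a generic polynomial $g$ of degree $2n$ by a generic monic polynomial $f$ of degree $n$.
\end{corollary}

\begin{proof}
If $P(0)=1$, then $P^{-1}\equiv\sum_{j\le n}(1-P)^j\pmod{t^{n+1}}$, and Lemma~\ref{lem:power} applies. The quotient $q$ is determined by
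\[
t^nq(1/t)\equiv t^{2n}g(1/t)\cdot\bigl(t^nf(1/t)\bigr)^{-1}\pmod{t^{n+1}},
\]
and the remainder is $g-qf$.
\end{proof}

\subsection{Resultants}

Andrews and Wigderson \cite{AW} reach symmetric functions of the roots of a polynomial through its power sums. We follow the same route with Witt coordinates.

\begin{theorem}\label{thm:resultant}
Let $f$ be a generic monic polynomial of degree $n$, and let $g$ be a generic polynomial of degree $n$. As a polynomial in their coefficients, $\Res(f,g)$ has depth $O(\log n)$.
\end{theorem}

\begin{proof}
To verify identities, we may write $f(X)=\prod_i(X-\alpha_i)$ with variables $\alpha_1,\dots,\alpha_n$, because the coefficients of this product are algebraically independent. For $e\ge0$, let $F_e(T)=\prod_i(1-\alpha_i^eT)$. Then $F_0=(1-T)^n$, and $F_1$ is the reversal of $f$. Put $a_u=z_u(F_1)$. For $e\ge1$, we have
\[
F_e(T)=\prod_{u\ge1}\bigl(1-a_u^{e/\delta}T^{u/\delta}\bigr)^\delta,\qquad\delta=\gcd(u,e).
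\]
Indeed, the $j$-th ghost component of either side is $\gh_{je}(F_1)$, by \eqref{eq:ghost}. As $F_e$ has degree $n$, only the factors with $u\le ne$ matter. By Proposition~\ref{prop:coordinates} and Theorem~\ref{thm:main-product}, the polynomials $F_e$ with $e\le n^2$ have depth $O(\log n)$ in the coefficients of $f$.

Next, consider the series in $s$ with constant term $1$ whose $d$-th coefficient is a polynomial in $X$ of degree at most $dn$ for every $d$. They form a group. Removing one power of $s$ at a time, we can therefore write
\[
1+s\,g(X)=\prod_{d\ge1}\prod_{e=0}^{dn}\bigl(1-\zeta_{d,e}\,s^dX^e\bigr).
\]
Substitute $X=t$ and $s=t^B$, where $B=n^2+1$. The exponents $dB+e$ with $d\le n$ are distinct and less than $(n+1)B$, while all others are at least $(n+1)B$. Hence $\zeta_{d,e}=z_{dB+e}(1+t^Bg(t))$ for $d\le n$, which has depth $O(\log n)$ by Proposition~\ref{prop:coordinates}. Finally,
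\[
\Res(f,g)=[s^n]\prod_{i=1}^n\bigl(1+s\,g(\alpha_i)\bigr)=[s^n]\prod_{d=1}^n\prod_{e=0}^{dn}F_e\bigl(\zeta_{d,e}\,s^d\bigr),
\]
and Theorem~\ref{thm:main-product} applies to the right-hand side.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that the formula size of the elementary symmetric polynomials, and of iterated polynomial multiplication, is polynomial over every commutative ring. The exponent that our proof gives is large, and we have not tried to optimise it. Over large fields, the size of $e_{\lfloor n/2\rfloor}$ is $\Theta(n^2)$ \cite{CKSV,Orzel}, and it would be interesting to know whether the true exponent over $\F_2$ is larger than $2$. Our model is also non-uniform and allows arbitrary integer constants; we have not analysed their length or the cost of constructing the formulas.

Theorem~\ref{thm:descent} gives polynomial size for circuits of constant depth. Whether every polynomial-size \emph{formula} over $\F_{2^m}$, with $m$ logarithmic in the size, can be simulated at polynomial cost over $\F_2$ remains open. This would require a counterpart of Theorem~\ref{thm:main-product} for $3\times3$ matrices of polynomials. Our method does not extend to that setting, because merging binomials requires them to commute.

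Finally, our formulas are not homogeneous, since reduction modulo the polynomials of Lemma~\ref{lem:interpolation} mixes degrees. They therefore do not decide whether $e_d$ has \emph{homogeneous} formulas of polynomial size, a question raised by Nisan and Wigderson \cite{NW}; see also \cite{FLST}.

\end{document}
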